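\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sN}{s\mathcal{N}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vphi}{\varphi}
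\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Free Araki--Woods algebras and twisted groupoids]{Free Araki--Woods C$^*$-algebras are not twisted groupoid C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nontracial free Araki--Woods C$^*$-algebra is not the C$^*$-algebra, full or reduced, of any twisted locally compact Hausdorff groupoid. For \'etale groupoids, the obstruction survives Morita equivalence and tensor products with nuclear C$^*$-algebras. This answers a question of Buss and Sims with examples that are separable, simple, exact and $\cO_2$-stable. We also prove that a free Araki--Woods C$^*$-algebra remembers its von Neumann algebra.
\end{abstract}

\subjclass[2020]{46L05, 46L10, 46L54, 22A22}
\keywords{Free Araki--Woods algebras; Twisted groupoids; Cartan subalgebras; Stable normalizers; Weak compactness}

\maketitle

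\section{Introduction}

Renault's construction \cite{Re80} produces a C$^*$-algebra from a locally compact groupoid and a twist. Its range is very wide. It contains the C$^*$-algebras of groups, of transformation groups and of graphs, every separable C$^*$-algebra with a Cartan subalgebra \cite{Re08}, and every classifiable simple C$^*$-algebra \cite{Li20}.

\begin{definition}
Let $G$ be a locally compact Hausdorff groupoid with a Haar system and let $\Sigma$ be a twist over $G$. A \emph{C$^*$-algebra of the twisted groupoid} $(G,\Sigma)$ is the completion of the convolution algebra $C_c(G;\Sigma)$ for a C$^*$-norm that lies between the reduced and the full norm.
\end{definition}

Buss and Sims \cite{BS21} showed that untwisted groupoid C$^*$-algebras are isomorphic to their opposites, which excludes some C$^*$-algebras. This obstruction disappears when a twist is allowed, and they raised the question whether \emph{every} C$^*$-algebra is the C$^*$-algebra of a twisted groupoid. The closest result known to us is due to Buss, Garcia and Pacheco \cite{BGP26}: the nonseparable algebra $\rB(\ell^2)$ is not the reduced C$^*$-algebra of a twisted \'etale groupoid.

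Von Neumann algebras provide obstructions of a related kind. Li and Renault \cite{LR19} used the strong solidity of the free group factors \cite{OP10} to show that $C^*_r(\mathbf{F}_n)$ has no Cartan subalgebra. Their argument relies on the trace, which is induced from a measure on the unit space of the groupoid. Of course, $C^*_r(\mathbf F_n)$ is itself a groupoid C$^*$-algebra.

We consider Shlyakhtenko's free Araki--Woods C$^*$-algebras $\Gamma(H_\R,U)$ \cite{Sh97}, attached to orthogonal representations $U$ of $\R$ on separable real Hilbert spaces. The basic example is the unital C$^*$-algebra
\[ C_\lambda = C^*\bigl(1,\ \ell(e_1) + \sqrt{\lambda}\,\ell(e_2)^*\bigr), \qquad 0<\lambda<1, \]
acting on the full Fock space of $\C^2$. It corresponds to a representation $U_\lambda$ by rotations of the plane, and its weak closure is a factor of type ${\rm III}_\lambda$. All these algebras are separable and exact. They are simple under mild assumptions \cite{Sh97}; see also \cite{MP10,KLW26}. For instance, Avitzour's criterion \cite{Av82} applies to $U = U_\lambda \oplus 1$.

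\begin{mainthm}
Let $U : \R \curvearrowright H_\R$ be a nontrivial orthogonal representation and let $D$ be a nonzero separable nuclear C$^*$-algebra.
\begin{itemize}
\item[$(1)$] No separable C$^*$-algebra that is Morita equivalent to $\Gamma(H_\R,U) \ot D$ is a C$^*$-algebra of a twisted \'etale groupoid.
\item[$(2)$] If $D$ is unital, then $\Gamma(H_\R,U) \ot D$ is not a C$^*$-algebra of any twisted groupoid.
\end{itemize}
In particular, these algebras have no Cartan subalgebra.
\end{mainthm}

For $D = \C$, we get a negative answer to the question of Buss and Sims by the algebra $C_\lambda$, which is generated by one explicit operator. For $D = \cO_2$, we get counterexamples that are simple, purely infinite and $KK$-contractible. As far as we know, no exact or $\cO_2$-stable counterexample was available, even for \'etale groupoids.

The same method applies to the isomorphism problem for these algebras. We show in Theorem \ref{thm.iso} that every isomorphism between two free Araki--Woods C$^*$-algebras extends to the factors that they generate. So the $C_\lambda$ are pairwise nonisomorphic, and the same holds for the $C_\lambda \ot \cO_2$.

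Write $C = \Gamma(H_\R,U)$ and $M = C''$. Boutonnet, Houdayer and Vaes \cite{BHV18} proved that $M$ is strongly solid (see \cite{Is26} for a recent extension to the $q$-deformed factors). Their idea is to extend the weak compactness argument of Ozawa and Popa \cite{OP10} from the normalizer of an amenable subalgebra $P$ to its \emph{stable normalizer}. This consists of the elements $x$ with $xPx^* \subset P$ and $x^*Px \subset P$, which need not preserve any trace on the center of $P$. Sections supported on bisections of an \'etale groupoid are elements of exactly this kind. However, the theorem of \cite{BHV18} does not suffice here, because a groupoid model for $C$ need not be related to $M$. The representations induced from the unit space could all be disjoint from the Fock representation.

We therefore carry the idea of \cite{BHV18} over to an arbitrary representation $\pi$ of $C$ and an amenable subalgebra $P$ of its commutant. As in \cite{OP10,BHV18}, we compose a state with finite rank approximations of the identity and take square roots. The new point, Proposition \ref{prop.WC}, is that these vectors assemble into one isometry, which does not depend on the state. We deduce this from the variational formula of Pusz and Woronowicz \cite{PW75} and Uhlmann's monotonicity argument \cite{Uh77}. The independence of the state replaces the Radon--Nikodym corrections of \cite[Proposition 3.6]{BHV18}. As in \cite{PV14,BIP21}, we then evaluate the vectors on a nuclear algebra that commutes with the right action of $C$ modulo the compacts. The outcome is Theorem \ref{thm.stable}. It forces every groupoid model of $C \ot D$ to be amenable, which is impossible since $C \ot D$ is not nuclear.

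\section{Preliminaries}\label{sec.prelim}

\subsection{Background on von Neumann algebras}

Representations are nondegenerate and act on separable Hilbert spaces. The symbol $\ot$ between C$^*$-algebras is the minimal tensor product, and ucp stands for unital completely positive. A von Neumann algebra is amenable, semifinite, or of type ${\rm III}$ if and only if its commutant is.

We write $\rL^2(N)$ for the standard form of $N$, with right action $\xi x = Jx^*J\xi$, and $\rho^{1/2}$ for the positive vector that implements $\rho \in N_*^+$. The Powers--St{\o}rmer inequality says that $\|\rho^{1/2} - \psi^{1/2}\|^2 \leq \|\rho - \psi\|$. For faithful $\rho,\psi \in N_*^+$ and $x \in N$, put
\[ s(\rho,\psi;x) = \langle x \rho^{1/2}, \psi^{1/2} x \rangle . \]

\begin{lem}[\cite{PW75}]\label{lem.PW}
We have
\[ s(\rho,\psi;x) = \frac1\pi \int_0^\infty \inf_{z \in N} \Bigl( \rho\bigl((x-z)^*(x-z)\bigr) + t^{-1} \psi(zz^*) \Bigr) \, \frac{dt}{\sqrt t} \, . \]
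The infimum is unchanged if $z$ is restricted to a weakly dense $*$-subalgebra.
\end{lem}
\begin{proof}
Let $\Delta$ be the relative modular operator. The subspace $N\rho^{1/2}$ is a core for $\Delta^{1/2}$, and $\Delta^{1/2} z \rho^{1/2} = \psi^{1/2} z$. With $\xi = x\rho^{1/2}$, the infimum equals
\[ \inf_\eta \bigl( \|\xi - \eta\|^2 + t^{-1} \|\Delta^{1/2}\eta\|^2 \bigr) = \langle \Delta(t+\Delta)^{-1}\xi,\xi\rangle . \]
Now use $\int_0^\infty a(t+a)^{-1} t^{-1/2}\,dt = \pi a^{1/2}$. The last assertion follows from Kaplansky's density theorem.
\end{proof}

\begin{lem}\label{lem.nuclear}
Let $A \subset B$ be a unital inclusion of C$^*$-algebras with $B$ nuclear, and let $\sigma$ be a representation of $A$. If $\sigma$ extends to a ucp map $B \to \sigma(A)''$, then $\sigma(A)''$ is amenable.
\end{lem}
\begin{proof}
The map extends to a normal ucp map $\Psi : B^{**} \to \sigma(A)''$. Let $z \in A^{**}$ be the central cover of $\sigma$, so that $\Psi$ identifies $A^{**}z$ with $\sigma(A)''$. Then $\Psi$ gives a conditional expectation from the amenable algebra $zB^{**}z$ onto $A^{**}z$.
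\end{proof}

For an inclusion of von Neumann algebras $P \subset R$, set
\[ \sN_R(P) = \{ x \in R \mid xPx^* \subset P \text{ and } x^*Px \subset P \} . \]
When $P$ is $\sigma$-finite, \cite[Lemma 3.4(3)]{BHV18} states that
\begin{equation}\label{eq.BHV}
\sN_R(P)'' \ovt \rB(\ell^2) = \mathcal N_{R \ovt \rB(\ell^2)}\bigl(P \ovt \rB(\ell^2)\bigr)'' ,
\end{equation}
where $\mathcal N$ denotes the group of normalizing unitaries.

\subsection{Free Araki--Woods algebras}

Let $H$ be the complexification of $H_\R$ and write $U_t = A^{{\rm i}t}$. Put $K_\R = (2/(1+A^{-1}))^{1/2} H_\R$. On the full Fock space $\mathcal F(H)$, consider the left creation operators $\ell(\xi)$. Then $C = \Gamma(H_\R,U)$ is the unital C$^*$-algebra generated by the operators $\ell(\xi) + \ell(\xi)^*$, $\xi \in K_\R$. The vacuum vector is cyclic and separating for $M = C''$, so that $\mathcal F(H) = \rL^2(M)$. If $\dim H_\R \geq 2$, then $M$ is a full nonamenable factor, and it is of type ${\rm III}$ when $U$ is nontrivial \cite{Sh97,Va05}.

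We need two further properties of the inclusion $C \subset M$.

\begin{prop}\label{prop.FAW}
The following hold.
\begin{itemize}
\item[(AP)] There is a sequence of normal finite rank maps $\vphi_n : M \to M$ with range in $C$, such that $\|\vphi_n\|_{\cb} \to 1$ and $\|\vphi_n(c) - c\| \to 0$ for all $c \in C$.
\item[(AO)] There is a nuclear C$^*$-algebra $B$ with $C \subset B \subset \rB(\rL^2(M))$, such that $[b,JcJ]$ is compact for all $b \in B$ and $c \in C$.
\end{itemize}
\end{prop}
\begin{proof}
For (AP), take the maps constructed by Houdayer and Ricard in \cite[Section 3]{HR11}, namely $\vphi_n = m_n \circ \Gamma(T_n)$. Here $m_n$ is a normal map with $\|m_n\|_{\cb} \to 1$ that multiplies Wick words of length $d$ by $f_n(d)$, where the functions $f_n$ have finite support and tend to $1$ pointwise. The $T_n$ are finite rank contractions of $H$ that preserve $K_\R$ and tend to $1$ strongly, and $\Gamma(T_n)$ is the normal ucp map that applies $T_n$ to each letter of a Wick word. The range of $\vphi_n$ is spanned by finitely many Wick words, so it lies in $C$. Wick words with letters in $K_\R$ span a dense subspace of $C$ and depend on their letters norm continuously. Hence $\vphi_n \to \id$ pointwise in norm on $C$.

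Property (AO) is the strong form of Ozawa's condition \cite{Oz04} considered in \cite{HI17}. Let $B$ be the Cuntz--Toeplitz algebra generated by all the $\ell(\xi)$, which is nuclear. The algebra $JCJ$ is generated by operators $r(\eta) + r(\eta)^*$, where $r(\eta)$ is a right creation operator. Their commutators with $\ell(\xi)$ have rank at most one.
\end{proof}

\subsection{Twisted \'etale groupoids}

We view $C_c(G;\Sigma)$ as the space of compactly supported continuous sections of the line bundle associated with $\Sigma$. Suppose that $G$ is \'etale. If $C^*_r(G,\Sigma)$ is separable, then $G$ is second countable. Indeed, $C^*_r(G,\Sigma)$ maps contractively onto a dense subspace of $C_0(G;\Sigma)$, and the sets $\{|f| > 1/2\}$ form a base of $G$ when $f$ runs through a dense subset of $C_0(G;\Sigma)$.

Assume that $G$ is second countable and let $\mu$ be a quasi-invariant probability measure on $G^0$. Denote by $N_\mu$ the von Neumann algebra generated by the representation of $C^*_r(G,\Sigma)$ induced from $\mu$. It acts in standard form on the $\rL^2$-sections over $G$. Restriction to $G^0$ is a faithful normal conditional expectation $E$ onto $A_\mu = \rL^\infty(G^0,\mu)$. The modular group of $\mu \circ E$ is multiplication by $\delta^{{\rm i}t}$, where $\delta$ is the Radon--Nikodym cocycle of $\mu$. See \cite{Ha78,Re80} for these facts.

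\begin{lem}\label{lem.groupoid}
Let $(G,\Sigma)$ be a second countable twisted \'etale groupoid.
\begin{itemize}
\item[$(1)$] We have $\sN_{N_\mu}(A_\mu)'' = N_\mu$, and $A_\mu' \cap N_\mu$ is a finite von Neumann algebra.
\item[$(2)$] If $N_\mu$ is amenable for every $\mu$, then $C^*(G,\Sigma) = C^*_r(G,\Sigma)$ and this algebra is nuclear.
\end{itemize}
\end{lem}
\begin{proof}
(1) Sections supported on open bisections belong to $\sN_{N_\mu}(A_\mu)$ and generate $N_\mu$. An element of $A_\mu' \cap N_\mu$, viewed as a section, is supported on the isotropy of $G$. There $\delta = 1$ almost everywhere. So $A_\mu' \cap N_\mu$ is contained in the centralizer of $\mu \circ E$.

(2) Let $F : \rB(\rL^2(N_\mu)) \to N_\mu$ be a conditional expectation, and restrict $E \circ F$ to the multiplication operators $\rL^\infty(G)$. We get a unital positive $A_\mu$-linear map $\rL^\infty(G) \to A_\mu$. Left translation by a Borel bisection is implemented on $\rL^\infty(G)$ by a partial isometry of $N_\mu$, because the twist cancels under conjugation. So our map is an invariant mean, and the measured groupoid $(G,\mu)$ is amenable. As this holds for every $\mu$ and $G$ is \'etale, $G$ is topologically amenable \cite[Theorem 3.3.7]{ADR00}. For such groupoids, the full and reduced twisted algebras coincide \cite{SW13} and are nuclear \cite{Ta14}.
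\end{proof}

\section{Stable normalizers in arbitrary representations}\label{sec.stable}

In this section, $M$ is any factor with separable predual and $C \subset M$ is a weakly dense separable unital C$^*$-subalgebra that satisfies (AP) and (AO). We fix $(\vphi_n)$ and $B$ as in Proposition \ref{prop.FAW}.

Let $\pi : C \to \rB(K)$ be a representation and let $P \subset \pi(C)'$ be an amenable von Neumann subalgebra. Put
\[ N = \pi(C) \vee P, \qquad \cC = C \ot P, \qquad \cM = M \ovt P, \qquad \cH = \rL^2(M) \ot \rL^2(P) = \rL^2(\cM) . \]
Since $P$ is semidiscrete, $c \ot p \mapsto \pi(c)p$ extends to a $*$-homomorphism $\cC \to N$ \cite{EL77}. We denote it by $\pi$ as well.

We call the pair $(\pi,P)$ \emph{singular} if the representation $\pi$ of $\cC$ is disjoint from the inclusion $\cC \subset \cM$. If the pair is not singular, then $\pi$ induces an isomorphism from $M \ovt P_0$ onto a direct summand of $N$, for some nonzero direct summand $P_0$ of $P$.

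\begin{thm}\label{thm.stable}
If $(\pi,P)$ is singular, then there is a ucp map $\Phi : B \to N$ such that $\Phi|_C = \pi$ and $\Phi(B)$ commutes with $\sN_{\pi(C)'}(P)$.
\end{thm}

\subsection{A weak compactness argument that does not depend on the state}

Define
\[ \theta_n = \pi \circ (\vphi_n \ot \id) : \cM \to N . \]
Since $\vphi_n$ is normal and has finite rank, $\vphi_n \ot \id$ maps $\cM$ into the algebraic tensor product of $C$ and $P$, and $\theta_n$ is normal. We have $\|\theta_n\|_{\cb} \leq \kappa_n := \|\vphi_n\|_{\cb} \to 1$, and $\|\theta_n(x) - \pi(x)\| \to 0$ for all $x \in \cC$.

\begin{lem}\label{lem.schwarz}
For every $\rho \in N_*^+$, there are faithful $\rho_n \in \cM_*^+$ such that $\|\rho_n - \rho \circ \theta_n\| \to 0$ and, for all $a \in \cM$,
\begin{equation}\label{eq.schwarz}
\rho\bigl(\theta_n(a)^*\theta_n(a)\bigr) \leq \kappa_n\, \rho_n(a^*a), \qquad \rho\bigl(\theta_n(a)\theta_n(a)^*\bigr) \leq \kappa_n\, \rho_n(aa^*) .
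\end{equation}
\end{lem}
\begin{proof}
Represent $N$ on $\rL^2(N)$ and put $\zeta = \rho^{1/2}$. By the factorization theorem for normal completely bounded maps, $\theta_n(a) = S_n^* \sigma_n(a) T_n$, where $\sigma_n$ is a normal representation of $\cM$ and $\|S_n\|^2, \|T_n\|^2 \leq \kappa_n$. Since
\[ 0 \leq (S_n - T_n)^*(S_n - T_n) \leq 2\kappa_n - \theta_n(1) - \theta_n(1)^* , \]
we have $\|S_n - T_n\| \to 0$. Hence the normal positive functionals
\[ \omega_n = \langle \sigma_n(\cdot) T_n\zeta, T_n\zeta\rangle \quad\text{and}\quad \omega_n' = \langle \sigma_n(\cdot) S_n\zeta, S_n\zeta\rangle \]
are both at distance $o(1)$ from $\rho \circ \theta_n$. Moreover,
\[ \|\theta_n(a)\zeta\|^2 \leq \kappa_n\, \omega_n(a^*a) \quad\text{and}\quad \|\theta_n(a)^*\zeta\|^2 \leq \kappa_n\, \omega_n'(aa^*) . \]
Take $\rho_n = \omega_n + (\omega_n' - \omega_n)_+ + n^{-1}\chi$, where $\chi$ is a faithful normal state on $\cM$. It dominates both $\omega_n$ and $\omega_n'$.
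\end{proof}

Fix a free ultrafilter $\mathcal U$ on $\N$. Every bounded operator on $\cH$ acts diagonally on the Hilbert space ultrapower $\cH^{\mathcal U}$. For $\rho \in N_*^+$, put
\[ \xi(\rho) = (\rho_n^{1/2})_n \in \cH^{\mathcal U} , \]
where $\rho_n \in \cM_*^+$ is any sequence with $\|\rho_n - \rho \circ \theta_n\| \to 0$. By the Powers--St{\o}rmer inequality, $\xi(\rho)$ does not depend on the choice of this sequence.

\begin{prop}[Weak compactness]\label{prop.WC}
There is an isometry $V : \rL^2(N) \to \cH^{\mathcal U}$ such that
\[ V\bigl(\pi(x)\,\rho^{1/2}\,\pi(y)\bigr) = x\,\xi(\rho)\,y \]
for all $x,y \in \cC$ and all faithful $\rho \in N_*^+$. If $(\pi,P)$ is singular, then $(k \ot 1)V = 0$ for every compact operator $k$ on $\rL^2(M)$.
\end{prop}
\begin{proof}
Let $\rho,\psi \in N_*^+$ be faithful, and choose $\rho_n,\psi_n$ as in Lemma \ref{lem.schwarz}. We claim that
\begin{equation}\label{eq.claim}
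\lim_n s(\rho_n,\psi_n;x) = s(\rho,\psi;\pi(x)) \quad\text{for all } x \in \cC .
\end{equation}
For $z \in \cM$ and $t > 0$, \eqref{eq.schwarz} gives
\begin{multline*}
\rho\bigl((\theta_n(x) - \theta_n(z))^*(\theta_n(x) - \theta_n(z))\bigr) + t^{-1}\psi\bigl(\theta_n(z)\theta_n(z)^*\bigr) \\
\leq \kappa_n \Bigl( \rho_n\bigl((x-z)^*(x-z)\bigr) + t^{-1}\psi_n(zz^*) \Bigr) .
\end{multline*}
By Lemma \ref{lem.PW}, $s(\rho,\psi;\theta_n(x)) \leq \kappa_n\, s(\rho_n,\psi_n;x)$. Since $\theta_n(x) \to \pi(x)$ in norm, we get
\[ s(\rho,\psi;\pi(x)) \leq \liminf_n s(\rho_n,\psi_n;x) . \]

For the opposite inequality, note that $\rho_n \to \rho \circ \pi$ and $\psi_n \to \psi \circ \pi$ pointwise on $\cC$. Both infima in Lemma \ref{lem.PW} can be computed over $z \in \cC$. So, for each $t$, the upper limit of the infimum for $(\rho_n,\psi_n;x)$ is at most the infimum for $(\rho,\psi;\pi(x))$. Taking $z = 0$ and $z = x$ shows that these infima are bounded by a constant times $\min(1,t^{-1})$, which is integrable for $t^{-1/2}dt$. Fatou's lemma finishes the proof of \eqref{eq.claim}.

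Polarizing \eqref{eq.claim}, we obtain
\[ \langle x\,\xi(\rho)\,y, \xi(\psi) \rangle = \langle \pi(x)\rho^{1/2}\pi(y), \psi^{1/2} \rangle \quad\text{for all } x,y \in \cC . \]
So the formula for $V$ preserves all inner products, including those between vectors that come from different functionals. The vectors $\pi(x)\rho^{1/2}\pi(y)$ are total in $\rL^2(N)$, and the first assertion follows.

Now assume that $(\pi,P)$ is singular. Let $\rho$ be a faithful normal state on $N$ and put $\xi_n = \rho_n^{1/2}$. Let $k$ be the projection onto the span of a unit vector $\eta \in \rL^2(M)$, and write $(k \ot 1)\xi_n = \eta \ot \eta_n$. Since $\theta_n(1 \ot p) = \pi(\vphi_n(1))p$, there is a sequence $\eps_n \to 0$ such that
\[ \langle p\eta_n,\eta_n\rangle \leq \rho_n(1 \ot p) \leq \rho(p) + \eps_n\|p\| \quad\text{for all } p \in P^+ . \]
Put $\chi = \langle\,\cdot\,\eta,\eta\rangle \ot \rho|_P \in \cM_*^+$. Let $c \in \cC$ with $0 \leq c \leq 1$. Applying the last inequality to the slice of $c$ by $\langle\,\cdot\,\eta,\eta\rangle$, we get $\|c(\eta \ot \eta_n)\|^2 \leq \chi(c) + \eps_n$. Also,
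\[ \|\eta_n\|^2 = \langle \xi_n, \eta \ot \eta_n\rangle \leq \|(1-c)\xi_n\|\,\|\eta_n\| + \|\xi_n\|\,\|c(\eta \ot \eta_n)\| . \]
Therefore
\[ \limsup_n \|\eta_n\|^2 \leq \rho(1 - \pi(c))^{1/2} + \chi(c)^{1/2} . \]
By singularity, the image of $\cC$ is weakly dense in $N \oplus \cM$. By Kaplansky's theorem, we can choose $c$ so that the right hand side is arbitrarily small. So $(k \ot 1)\xi(\rho) = 0$ for rank one projections $k$, and hence for all compact $k$. Finally, if $x = c \ot p$ and $y = d \ot q$, then
\[ (k \ot 1)\bigl(x\,\xi(\rho)\,y\bigr) = (1 \ot p\,Jq^*J)\,(k\,c\,Jd^*J \ot 1)\,\xi(\rho) = 0 . \]
Such vectors are total in the range of $V$.
\end{proof}

\subsection{Invariance under the stable normalizer}

\begin{proof}[Proof of Theorem \ref{thm.stable}]
Define the ucp map
\[ \Phi_P : B \to \rB(\rL^2(N)), \qquad \Phi_P(b) = V^*(b \ot 1)V . \]
The isometry $V$ intertwines the left actions and the right actions of $\cC$. Hence $\Phi_P|_C = \pi$, and $\Phi_P(B)$ commutes with the left and right actions of $P$. By (AO) and the last assertion of Proposition \ref{prop.WC}, it also commutes with the right action of $\pi(C)$. So it commutes with the right action of $N$, and $\Phi_P(B) \subset N \cap P'$. For every faithful $\rho \in N_*^+$, we have
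\begin{equation}\label{eq.Phi}
\rho(\Phi_P(b)) = \langle (b \ot 1)\xi(\rho), \xi(\rho)\rangle .
\end{equation}

Let $u \in \pi(C)'$ be a unitary that normalizes $P$. Then $\alpha = \Ad u$ is an automorphism of $N$. Put $\beta = \alpha|_P$, and let $w$ be its canonical implementation on $\rL^2(P)$. Since $\alpha$ fixes $\pi(C)$ pointwise, $\alpha \circ \theta_n = \theta_n \circ (\id \ot \beta)$. It follows that
\[ \xi(\rho \circ \alpha) = (1 \ot w^*)\,\xi(\rho) . \]
As $1 \ot w$ commutes with $b \ot 1$, \eqref{eq.Phi} shows that $\rho(\alpha(\Phi_P(b))) = \rho(\Phi_P(b))$ for every faithful $\rho$. Thus $\Phi_P(B)$ commutes with $u$.

To reach the stable normalizer, apply the above to the representation $\pi \ot 1$ on $K \ot \ell^2$ and to $\widetilde P = P \ovt \rB(\ell^2)$. This pair is again singular, as one sees by cutting with a minimal projection of $\rB(\ell^2)$. The map $\Phi_{\widetilde P}$ takes values in $N \ovt \rB(\ell^2)$ and its range commutes with $1 \ot \rB(\ell^2)$. So $\Phi_{\widetilde P} = \Phi \ot 1$ for a ucp map $\Phi : B \to N$ that extends $\pi$. Its range commutes with all unitaries of $\pi(C)' \ovt \rB(\ell^2)$ that normalize $\widetilde P$. By \eqref{eq.BHV}, $\Phi(B)$ commutes with $\sN_{\pi(C)'}(P)$.
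\end{proof}

\subsection{Consequences for commutants}

\begin{cor}\label{cor.commutant}
Let $D$ be a separable nuclear C$^*$-algebra and let $\sigma$ be a representation of $C \ot D$ whose commutant $R$ is nonamenable. Let $Q \subset R$ be an amenable von Neumann subalgebra with $\sN_R(Q)'' = R$. Then $(Q' \cap R)'$ has a nonzero direct summand isomorphic to $M \ovt P_0$, with $P_0$ amenable.

If $D = \C$, then a nonzero subrepresentation of $\sigma$ extends normally to $M$.
\end{cor}
\begin{proof}
Adjoining a unit to $D$ does not change $R$, so we may assume that $D$ is unital. Put $\pi = \sigma(\,\cdot \ot 1)$ and $P = \sigma(1 \ot D)'' \vee Q$. By \cite{Co76}, $Q$ is generated by a nuclear C$^*$-algebra $Q_0$. So $P$ is generated by a representation of $D \ot Q_0$ and is amenable. We have
\[ \pi(C) \vee P = R' \vee Q = (Q' \cap R)' . \]
It suffices to show that $(\pi,P)$ is not singular. For the last assertion, we then take $Q = \C 1$, which is normalized by all unitaries of $R$.

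Suppose that $(\pi,P)$ is singular, and take $\Phi$ from Theorem \ref{thm.stable}. The elements of $\sN_R(Q)$ commute with $\sigma(1 \ot D)$, so they belong to $\sN_{\pi(C)'}(P)$. So do the elements of $P$. Hence $\Phi(B)$ commutes with $R$ and with $\sigma(1 \ot D)$. Since $D$ is nuclear, $b \ot d \mapsto \Phi(b)\sigma(1 \ot d)$ defines a ucp map
\[ B \ot D \to R' = \sigma(C \ot D)'' \]
that extends $\sigma$. By Lemma \ref{lem.nuclear}, $R'$ is amenable. This contradicts the assumption on $R$.
\end{proof}

\section{Proof of the main theorem}

The following lemma reduces the unital case to \'etale groupoids.

\begin{lem}\label{lem.etale}
Let $G$ be a locally compact Hausdorff groupoid with a Haar system and a twist $\Sigma$. If $C^*_r(G,\Sigma)$ is unital, then $G$ is \'etale.
\end{lem}
\begin{proof}
For $y \in G^0$, let $\lambda_y$ be the right Haar measure on the source fiber $G_y$. It has full support. The regular representation on the $\rL^2$-sections over $G_y$ is given by
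\[ (\pi_y(f)\xi)(\gamma) = \int_{G_y} f(\gamma\eta^{-1})\,\xi(\eta)\,d\lambda_y(\eta) . \]
Choose $f \in C_c(G;\Sigma)$ with $\|f - 1\| < 1/2$. Then $|\langle \pi_y(f)\xi,\xi\rangle| > 1/2$ for all $y$ and all unit vectors $\xi$.

Fix $x \in G^0$. Take a compact neighborhood $W_0 \subset G$ of $x$ over which the line bundle has a continuous section $e$ of norm one. Put $m = \sup_y \lambda_y(W_0 \cap G_y) < \infty$. For $\gamma,\eta \in W_0$ with the same source, define the scalar $k(\gamma,\eta)$ by
\[ f(\gamma\eta^{-1})\,e(\eta) = k(\gamma,\eta)\,e(\gamma) . \]
The function $k$ is continuous. So there is an open neighborhood $W \subset W_0$ of $x$ such that $|k(\gamma,\eta) - k(x,x)| \leq 1/(2m)$ for all such $\gamma,\eta \in W$.

Suppose that some $W \cap G_y$ contains two points. Then there is a function $h$ on $W \cap G_y$ with $\|h\|_2 = 1$ and $\int h\,d\lambda_y = 0$. For $\xi = he$, we get
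\[ |\langle \pi_y(f)\xi,\xi\rangle| = \Bigl| \iint \bigl(k(\gamma,\eta) - k(x,x)\bigr)\, h(\eta)\overline{h(\gamma)}\,d\lambda_y(\eta)\,d\lambda_y(\gamma) \Bigr| \leq \frac{\|h\|_1^2}{2m} \leq \frac12 , \]
a contradiction. So the source map $s$ is injective on $W$, and the open neighborhood $W \cap s^{-1}(W \cap G^0)$ of $x$ consists of units. Thus $G^0$ is open in $G$. A groupoid with open unit space and a Haar system is \'etale, and its Haar system consists of counting measures up to a continuous positive weight \cite[Section I.2]{Re80}. This weight does not affect the C$^*$-algebras.
\end{proof}

\begin{proof}[Proof of the main theorem]
Put $C = \Gamma(H_\R,U)$ and $M = C''$. Then $M$ is a nonamenable factor of type ${\rm III}$, and Section \ref{sec.stable} applies by Proposition \ref{prop.FAW}.

(1) Let $A$ be separable and Morita equivalent to $C \ot D$. By \cite{Ri74}, the representations of $A$ correspond to those of $C \ot D$, and corresponding representations have isomorphic commutants. The tensor product of the Fock representation of $C$ with an irreducible representation of $D$ has commutant $JMJ \ot 1$, which is nonamenable. Hence $A$ is not nuclear.

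Assume that $A$ is a C$^*$-algebra of a twisted \'etale groupoid $(G,\Sigma)$. Its quotient $C^*_r(G,\Sigma)$ is separable, so $G$ is second countable. By Lemma \ref{lem.groupoid}(2), there is a quasi-invariant probability measure $\mu$ such that $N_\mu$ is nonamenable. The representation of $A$ induced from $\mu$ has commutant $JN_\mu J$. So $C \ot D$ has a representation whose commutant $R$ is anti-isomorphic to $N_\mu$. Let $Q \subset R$ be the abelian subalgebra that corresponds to $A_\mu$. By Lemma \ref{lem.groupoid}(1), $\sN_R(Q)'' = R$ and $Q' \cap R$ is finite. In particular, $(Q' \cap R)'$ is semifinite.

On the other hand, Corollary \ref{cor.commutant} shows that $(Q' \cap R)'$ has a nonzero direct summand of the form $M \ovt P_0$. This summand is of type ${\rm III}$, which is a contradiction.

(2) If $C \ot D$ is a C$^*$-algebra of a twisted groupoid $(G,\Sigma)$, then its quotient $C^*_r(G,\Sigma)$ is unital. By Lemma \ref{lem.etale}, $G$ is \'etale, and this contradicts (1).

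Finally, a separable C$^*$-algebra with a Cartan subalgebra is the reduced C$^*$-algebra of a twisted \'etale groupoid \cite{Re08}.
\end{proof}

\section{Further remarks on the isomorphism problem}

For $i = 1,2$, let $C_i = \Gamma(H_{\R,i},U_i)$ with $\dim H_{\R,i} \geq 2$, and put $M_i = C_i''$.

\begin{thm}\label{thm.iso}
The following hold.
\begin{itemize}
\item[$(1)$] Every $*$-isomorphism $C_1 \to C_2$ extends to a $*$-isomorphism $M_1 \to M_2$.
\item[$(2)$] Let $D_1,D_2$ be nonzero separable nuclear C$^*$-algebras. If $C_1 \ot D_1$ and $C_2 \ot D_2$ are Morita equivalent, then $M_1 \ovt \rB(\ell^2) \cong M_2 \ovt \rB(\ell^2)$.
\end{itemize}
\end{thm}
\begin{proof}
(1) Composing the isomorphism with the Fock representation of $C_2$, we get a factor representation of $C_1$ with nonamenable commutant. By Corollary \ref{cor.commutant}, it has a nonzero subrepresentation that is normal on $M_1$. So it is quasi-equivalent to the Fock representation of $C_1$.

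(2) As in the proof of the main theorem, $C_1 \ot D_1$ has a representation whose commutant $R$ is anti-isomorphic to $M_2$. Then $R'$ is a factor that is stably isomorphic to $M_2$. By Corollary \ref{cor.commutant} with $Q = \C 1$, we have $R' \cong M_1 \ovt P_0$ for an amenable factor $P_0$. Since $M_2$ is full, so is $R'$. Amenable factors that are not of type ${\rm I}$ have nontrivial centralizing sequences, so $P_0$ is of type ${\rm I}$.
\end{proof}

The factor $C_\lambda''$ is of type ${\rm III}_\lambda$. Hence, for every nonzero separable nuclear $D$, the algebras $C_\lambda \ot D$, $0 < \lambda < 1$, are pairwise not Morita equivalent. More generally, for nontrivial almost periodic $U$, Shlyakhtenko's classification \cite{Sh97} and Theorem \ref{thm.iso} show that $\Gamma(H_\R,U) \ot D$ remembers the subgroup of $\R_+^*$ generated by the eigenvalues of the generator of $U$. We do not address the converse of Theorem \ref{thm.iso}(1).

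\begin{rem}
The proof of the main theorem uses only (AP), (AO) and the fact that $M$ is a nonamenable factor of type ${\rm III}$. The type ${\rm III}$ assumption cannot be dropped, since $C^*_r(\mathbf F_2)$ has all the other properties. In part (1), the \'etale assumption is what makes $A_\mu' \cap N_\mu$ finite. We make no claim about Morita equivalence with algebras of non-\'etale groupoids, or about non-Hausdorff groupoids.
\end{rem}

\begin{thebibliography}{BHV18}

\bibitem[ADR00]{ADR00} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}. Monographies de L'Enseignement Math\'ematique {\bf 36}, Geneva, 2000.

\bibitem[Av82]{Av82} D. Avitzour, Free products of C$^*$-algebras. \emph{Trans. Amer. Math. Soc.} {\bf 271} (1982).

\bibitem[BHV18]{BHV18} R. Boutonnet, C. Houdayer and S. Vaes, Strong solidity of free Araki--Woods factors. \emph{Amer. J. Math.} {\bf 140} (2018).

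\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021).

\bibitem[BGP26]{BGP26} A. Buss, L. F. Garcia and T. Pacheco, $B(H)$ is not a twisted groupoid C$^*$-algebra. Preprint, 2026.

\bibitem[BS21]{BS21} A. Buss and A. Sims, Opposite algebras of groupoid C$^*$-algebras. \emph{Israel J. Math.} {\bf 244} (2021).

\bibitem[Co76]{Co76} A. Connes, Classification of injective factors. \emph{Ann. of Math.} {\bf 104} (1976).

\bibitem[EL77]{EL77} E. G. Effros and E. C. Lance, Tensor products of operator algebras. \emph{Adv. Math.} {\bf 25} (1977).

\bibitem[Ha78]{Ha78} P. Hahn, The regular representations of measure groupoids. \emph{Trans. Amer. Math. Soc.} {\bf 242} (1978).

\bibitem[HI17]{HI17} C. Houdayer and Y. Isono, Unique prime factorization and bicentralizer problem for a class of type III factors. \emph{Adv. Math.} {\bf 305} (2017).

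\bibitem[HR11]{HR11} C. Houdayer and \'E. Ricard, Approximation properties and absence of Cartan subalgebra for free Araki--Woods factors. \emph{Adv. Math.} {\bf 228} (2011).

\bibitem[Is26]{Is26} Y. Isono, A boundary approach to rigidity of $q$-Araki--Woods factors. arXiv:2610.27520.

\bibitem[KLW26]{KLW26} M. Kumar, X.-Q. Lu and S. Wang, Selflessness of $q$-Araki--Woods C$^*$-algebras. arXiv:2611.39154.

\bibitem[Li20]{Li20} X. Li, Every classifiable simple C$^*$-algebra has a Cartan subalgebra. \emph{Invent. Math.} {\bf 219} (2020).

\bibitem[LR19]{LR19} X. Li and J. Renault, Cartan subalgebras in C$^*$-algebras. Existence and uniqueness. \emph{Trans. Amer. Math. Soc.} {\bf 372} (2019).

\bibitem[MP10]{MP10} L. H. Mitchell and W. L. Paschke, Simplicity of C$^*$-algebras using unique eigenstates. \emph{J. Operator Theory} {\bf 64} (2010).

\bibitem[Oz04]{Oz04} N. Ozawa, Solid von Neumann algebras. \emph{Acta Math.} {\bf 192} (2004).

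\bibitem[OP10]{OP10} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.} {\bf 172} (2010).

\bibitem[PV14]{PV14} S. Popa and S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups. \emph{J. Reine Angew. Math.} {\bf 694} (2014).

\bibitem[PW75]{PW75} W. Pusz and S. L. Woronowicz, Functional calculus for sesquilinear forms and the purification map. \emph{Rep. Math. Phys.} {\bf 8} (1975).

\bibitem[Re80]{Re80} J. Renault, \emph{A groupoid approach to C$^*$-algebras}. Lecture Notes in Math. {\bf 793}, Springer, 1980.

\bibitem[Re08]{Re08} J. Renault, Cartan subalgebras in C$^*$-algebras. \emph{Irish Math. Soc. Bull.} {\bf 61} (2008).

\bibitem[Ri74]{Ri74} M. A. Rieffel, Morita equivalence for C$^*$-algebras and W$^*$-algebras. \emph{J. Pure Appl. Algebra} {\bf 5} (1974).

\bibitem[Sh97]{Sh97} D. Shlyakhtenko, Free quasi-free states. \emph{Pacific J. Math.} {\bf 177} (1997).

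\bibitem[SW13]{SW13} A. Sims and D. P. Williams, Amenability for Fell bundles over groupoids. \emph{Illinois J. Math.} {\bf 57} (2013).

\bibitem[Ta14]{Ta14} T. Takeishi, On nuclearity of C$^*$-algebras of Fell bundles over \'etale groupoids. \emph{Publ. Res. Inst. Math. Sci.} {\bf 50} (2014).

\bibitem[Uh77]{Uh77} A. Uhlmann, Relative entropy and the Wigner--Yanase--Dyson--Lieb concavity in an interpolation theory. \emph{Comm. Math. Phys.} {\bf 54} (1977).

\bibitem[Va05]{Va05} S. Vaes, \'Etats quasi-libres libres et facteurs de type III (d'apr\`es D. Shlyakhtenko). \emph{Ast\'erisque} {\bf 299} (2005).

\end{thebibliography}

\end{document}
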